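\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cliq}{Cliq}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\tH}{\widetilde H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}

\title{The lower bound theorem for flag spheres\\ and for spheres without large missing faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every flag normal $(d-1)$-pseudomanifold satisfies $f_1\ge(2d-3)f_0-2d(d-2)$, or equivalently $g_2\ge (d-3)(f_0-\frac{3d}{2})$. This is the inequality $\gamma_2\ge0$ of Gal's conjecture, in all dimensions, and it is sharp. For $d\ge 6$ the best previous bound was $g_2\ge(\frac12-o(1))f_0$. The proof is elementary and gives a combinatorial proof of the Charney--Davis inequality for flag $3$-spheres. We deduce sharp lower bounds on all face numbers and determine the case of equality, confirming a conjecture of Lutz and Nevo. For every $i\ge2$ we also prove the sharp lower bound, conjectured by Nevo, on the number of edges of a sphere with no missing faces of dimension greater than $i$. In particular, $4$-spheres with no missing faces of dimension greater than $2$ satisfy $g_2\ge g_1$.
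\end{abstract}

\section{Introduction}

For a $(d-1)$-dimensional simplicial complex $\Delta$, let $f_j$ be the number of $j$-dimensional faces, and put
\[
g_1=f_0-d-1,\qquad g_2=f_1-df_0+\binom{d+1}2,\qquad \gamma_2=f_1-(2d-3)f_0+2d(d-2).
\]
A \emph{missing face} is a minimal non-face $F$; its dimension is $|F|-1$. A complex is \emph{flag} if all its missing faces have dimension $1$, that is, if it is the clique complex of its graph.

The Lower Bound Theorem \cite{Barnette,Kalai,Fogelsanger,Tay} says that $g_2\ge0$ for all normal pseudomanifolds with $d\ge3$, and in particular for homology spheres. Much more is expected when there are no large missing faces. Gal \cite{Gal} conjectured that the $\gamma$-vector of a flag homology sphere is nonnegative. The first open part of this conjecture is $\gamma_2\ge0$. Nevo \cite[Conjectures 1.4 and 1.5]{Nevo09} conjectured sharp lower bounds for homology spheres with no missing faces of dimension greater than $i$, for every $i$.

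\subsection*{Previous results}
To our knowledge, the best results so far are the following.

\emph{Flag complexes.} Davis and Okun \cite{DO} used $\ell^2$-homology to prove $\gamma_2\ge0$ for flag homology $3$-spheres, which is the $3$-dimensional case of the Charney--Davis conjecture \cite{CD}. Gal \cite{Gal} deduced it for flag homology $4$-spheres. For $d\ge6$, Chudnovsky and Nevo \cite{CN23} proved $g_2\ge\frac{1-o(1)}{2d+1}f_0$, where $o(1)$ refers to $d\to\infty$. Novik and Zheng \cite{NZ} improved this to
\[
g_2\ \ge\ \frac{\sqrt{4d^2+12d-31}-(2d+1)}4\,f_0=\Big(\frac12-o(1)\Big)f_0
\]
for all flag normal $(d-1)$-pseudomanifolds with $d\ge5$. The conjectured coefficient of $f_0$ is $d-3$.

\emph{No missing faces of dimension greater than $i\ge2$.} For $i\ge d-2$, Nevo's conjectured bound on $f_1$ follows from the Lower Bound Theorem and its equality case. The first open case was $(i,d)=(2,5)$, where the conjecture reads $g_2\ge g_1=f_0-6$. Here Nevo \cite{Nevo09} proved $g_2\ge\frac6{91}f_0$, and Novik and Zheng \cite{NZ} proved $g_2\ge\frac25f_0-\frac65$.

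\subsection*{New results}
We replace both of these bounds of \cite{NZ} by the sharp ones. For $d\ge2$ and $n\ge2d$, let $J_{d,n}$ be the $(d-2)$-fold suspension of a cycle of length $n-2d+4$. It is a flag $(d-1)$-sphere with $n$ vertices and $\gamma_2=0$.

\begin{main}\label{thm:A}
Let $\Delta$ be a flag normal $(d-1)$-pseudomanifold with $n$ vertices, where $d\ge3$. Then
\[
\gamma_2(\Delta)\ \ge\ \gamma_2(\lk v)\ \ge\ 0\qquad\text{for every vertex }v.
\]
In particular, $g_2(\Delta)\ge(d-3)\big(n-\frac{3d}2\big)$. Moreover, for each $1\le j\le d-1$ we have $f_j(\Delta)\ge f_j(J_{d,n})$, with equality if and only if $\gamma_2(\Delta)=0$.
\end{main}

This proves the $\gamma_2$ part of Gal's conjecture and of the link conjecture of Chudnovsky and Nevo \cite[Conjecture 1.2]{CN20}, and the whole flag case of \cite[Conjecture 1.4]{Nevo09}. The next theorem proves \cite[Conjecture 6.1]{LN}. An \emph{octahedral} sphere is the boundary complex of a cross-polytope.

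\begin{main}\label{thm:B}
Let $\Delta$ be a flag normal $(d-1)$-pseudomanifold, where $d\ge3$. Then $\gamma_2(\Delta)=0$ if and only if there is a sequence of edge contractions from $\Delta$ to the octahedral $(d-1)$-sphere in which every complex is a flag PL sphere and every contracted edge has an octahedral link.
\end{main}

For $i\ge2$ and $d\ge1$ put
\[
k_i(d)=d-1+\Big\lceil\frac{d-2}i\Big\rceil .
\]

\begin{main}\label{thm:C}
Let $i,d\ge2$ and $k=k_i(d)$. Let $\Delta$ be a $(d-1)$-pseudomanifold with $n$ vertices and no missing faces of dimension greater than $i$. Then the graph of $\Delta$ is generically rigid in $\R^k$, and
\[
f_1(\Delta)\ \ge\ kn-\binom{k+1}2+\varepsilon,\qquad\text{where }
\varepsilon=\begin{cases}1&\text{if $i$ divides $d-2$,}\\0&\text{otherwise.}\end{cases}
\]
The bound is attained by a sphere for all $i$, $d$ and all possible $n$.
\end{main}

Theorems \ref{thm:A} and \ref{thm:C} together prove Nevo's conjectured bound on the number of edges for all $i$ and $d$. For $d\ge5$ and $i=d-3$, Theorem~\ref{thm:C} gives rigidity in $\R^{d+1}$ and $g_2\ge g_1$. This includes the case $(i,d)=(2,5)$. We do not prove the conjectures for $\gamma_j$ with $j\ge3$, nor the general bounds on higher face numbers when $i\ge2$.

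The proof of Theorem~\ref{thm:A} counts the edges lost when a connected set of vertices is contracted (Section~\ref{sec:flag}). It uses neither rigidity nor the Davis--Okun theorem. Section~\ref{sec:eq} treats equality. Section~\ref{sec:rig}, which is independent of those two sections, derives Theorem~\ref{thm:C} from a vanishing theorem for clique complexes of graphs that are closed in the rigidity matroid.

\section{Preliminaries}

Complexes are finite and contain the empty face. All chains and homology groups have coefficients in $\F_2$, and we use the augmented chain complex $\widetilde C(X)$. Thus $\tH_{-1}(X)\ne0$ exactly when $X=\{\emptyset\}$. We write $X[W]$ for the subcomplex induced on $W$, and $X-v$ for the one induced on all vertices but $v$. Induced subcomplexes and links of a flag complex are flag, and its links are induced subcomplexes.

Graph terminology refers to the graph of the complex. For a vertex set $T$, let $N(T)$ be the set of vertices outside $T$ with a neighbor in $T$, and let $N[T]=T\cup N(T)$. A vertex set is \emph{connected} if it is nonempty and induces a connected graph. The \emph{components} of a vertex set are its maximal connected subsets.

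A \emph{$(d-1)$-pseudomanifold} is a pure $(d-1)$-dimensional complex in which every $(d-2)$-face, or \emph{ridge}, lies in exactly two facets, and any two facets are joined by a sequence of facets in which consecutive ones share a ridge. Its only nonzero $(d-1)$-cycle is the sum of all facets. It is \emph{normal} if the link of every face of dimension at most $d-3$ is connected. It is standard that links in a normal pseudomanifold are normal pseudomanifolds. Homology spheres and connected closed homology manifolds, over any field, are normal pseudomanifolds.

The first lemma is due to Meshulam \cite{Meshulam} for $i=1$ and to Nevo \cite{Nevo09} in general.

\begin{lemma}\label{lem:size}
Suppose that $X$ has no missing faces of dimension greater than $i$, and that $\tH_{a-1}(X)\ne0$ for some $a\ge0$. Then $X$ has at least $a+\lceil a/i\rceil$ vertices. In particular, if $X$ is flag, it has at least $2a$ vertices.
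\end{lemma}

\begin{proof}
Let $X$ have $n$ vertices. By Hochster's formula, the graded Betti number $\beta_{n-a,n}$ of the Stanley--Reisner ring $\F_2[X]$ is $\dim\tH_{a-1}(X)\ne0$. By the Taylor resolution, $\beta_{p,n}=0$ when $n>(i+1)p$. (See \cite{MS} for both facts.) Hence $n\le(i+1)(n-a)$, that is, $n\ge a+a/i$.
\end{proof}

Call $X$ \emph{$d$-minimal} if $\tH_{d-1}(X)\ne0$ while $\tH_{d-1}$ vanishes on every proper induced subcomplex. Every $(d-1)$-pseudomanifold is $d$-minimal.

\begin{lemma}\label{lem:min}
Let $v$ be a vertex of a $d$-minimal complex $X$. Then the map
\[
\tH_{d-1}(X)\to H_{d-1}(X,X-v)\cong\tH_{d-2}(\lk v)
\]
is injective. If $X$ is flag, then $v$ has at least $2d-2$ neighbors.
\end{lemma}

\begin{proof}
Use the exact sequence of the pair $(X,X-v)$, and then apply Lemma~\ref{lem:size} to $\lk v$.
\end{proof}

For a vertex set $C$ in a pseudomanifold, let $\omega_C$ be the sum of all facets that meet $C$. A ridge occurs in $\partial\omega_C$ when exactly one of its two facets meets $C$. Therefore:
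\begin{equation}\label{eq:front}
\text{each ridge $\rho$ in $\partial\omega_C$ is disjoint from $C$, and $\rho\cup\{c\}$ is a facet for some $c\in C$.}
\end{equation}
The following facts are essentially known; compare \cite{Ath}.

\begin{lemma}\label{lem:basic}
Let $\Delta$ be a flag $(d-1)$-pseudomanifold with vertex set $V$, where $d\ge1$, and let $y\in V$.
\begin{enumerate}
\item[(a)] Every face of $\lk y$ lies in the link of some vertex outside $N[y]$.
\item[(b)] The set $V\setminus N[y]$ is connected, and $N(V\setminus N[y])=N(y)$.
\item[(c)] If $C$ is connected and $N[C]\ne V$, then $\tH_{d-2}(\Delta[N(C)])\neq0$, and so $|N(C)|\ge2d-2$.
\item[(d)] $|V|\ge2d$, with equality only if $\Delta$ is octahedral.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend the face to a facet $\rho$ of $\lk y$, and let $\rho\cup\{x\}$ be the facet of $\Delta$ containing $\rho$ other than $\rho\cup\{y\}$. If $x$ were adjacent to $y$, then $\rho\cup\{x,y\}$ would be a face with $d+1$ vertices.

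(b) By (a), $V\setminus N[y]$ is nonempty and has neighborhood $N(y)$. Let $C$ be one of its components. By \eqref{eq:front}, $z=\partial\omega_C$ is a cycle in $\Delta[N(y)]=\lk y$. So $\omega_C+y*z$ is a nonzero $(d-1)$-cycle with all vertices in $C\cup N[y]$. It is the sum of all facets, so $V=C\cup N[y]$.

(c) By \eqref{eq:front}, $\partial\omega_C$ is a cycle in $\Delta[N(C)]$. If it were the boundary of a chain $\eta$ of $\Delta[N(C)]$, then $\omega_C+\eta$ would be a nonzero $(d-1)$-cycle with all vertices in $N[C]\ne V$. This is impossible. The size bound follows from Lemma~\ref{lem:size}.

(d) The inequality follows from Lemma~\ref{lem:size}. If $|V|=2d$, then by Lemma~\ref{lem:min} and (b) every vertex has exactly one non-neighbor, so $\Delta$ is octahedral.
\end{proof}

\section{The contraction inequality and the proof of Theorem~\ref{thm:A}}\label{sec:flag}

In this section and the next, $\Delta$ is a flag normal $(d-1)$-pseudomanifold with vertex set $V$, $d\ge2$, and
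\[
D=2d-3 .
\]
For $T\subseteq V$, let $e(T)$ be the number of edges with at least one end in $T$. For connected $T$ put
\begin{align}
\lambda(T)&=e(T)-|N(T)|=f_1(\Delta[T])+\sum_{x\in N(T)}\big(|N(x)\cap T|-1\big),\label{eq:lambda}\\
\varphi(T)&=\lambda(T)-D\,(|T|-1).\notag
\end{align}
Thus $\lambda(T)$ is the number of edges lost when $T$ is contracted to a single vertex.

\begin{theorem}\label{thm:contr}
If $T$ is connected and $N[T]\ne V$, then $\varphi(T)\ge0$.
\end{theorem}

We prove this by cutting $T$ along a vertex link.

\paragraph{Setting.} Assume $d\ge3$. Let $T$ be connected, and let $y\in N(T)$ have a neighbor $u\notin N[T]$. Put $L=\lk y$. Let $A$ be a component of $T\cap N(y)$, let $\cC$ be the (possibly empty) set of components of $T\setminus A$, and put
\[
O=N(A)\setminus\big(T\cup N[y]\big).
\]
Since $A$ is a component of $T\cap N(y)$,
\begin{equation}\label{eq:comp}
\text{no vertex of $T\setminus A$ is adjacent both to $y$ and to a vertex of $A$.}
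\end{equation}
Partition $A$ into \emph{classes} by the equivalence relation generated by having a common neighbor in $O$. So for each $x\in O$, the set $N[x]$ meets exactly one class. For $C\in\cC$, let $q_C$ be the number of classes that meet $N(C)$. Since $T$ is connected, $q_C\ge1$.

\begin{lemma}\label{lem:tree}
$\displaystyle\sum_{x\in O}\big(|N(x)\cap A|-1\big)+\sum_{C\in\cC}(q_C-1)\ \ge\ |A|-1.$
\end{lemma}

\begin{proof}
Start with the partition of $A$ into singletons. For each $x\in O$ in turn, merge the blocks that meet $N(x)$. This lowers the number of blocks by at most $|N(x)\cap A|-1$, and at the end the blocks are the classes. Next, for each $C\in\cC$ in turn, merge the blocks that meet $N(C)$. This lowers the number of blocks by at most $q_C-1$.

By Lemma~\ref{lem:basic}(a), two adjacent vertices of $A$ have a common neighbor outside $N[y]$. That neighbor lies in $O$ or in some $C\in\cC$, so the two vertices end in the same block. As $A$ is connected, only one block remains.
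\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem:key}
For every $C\in\cC$, the number $s_C:=|N(C)\cap N[A]|-(D-1+q_C)$ is nonnegative.
\end{lemma}

\begin{proof}
Let $P=N(C)\cap A$. Let $Z$ be the set of vertices $x\notin T$ such that $\{x,a,c\}\in\Delta$ for some $a\in A$ and $c\in C$. Then $P$ and $Z$ are disjoint subsets of $N(C)\cap N[A]$, we have $|P|\ge q_C$, and $y\notin Z$ by \eqref{eq:comp}. If $|Z|\ge D-1$ we are done. So assume $|Z|<D-1=2(d-2)$. By Lemma~\ref{lem:size},
\begin{equation}\label{eq:Z}
\tH_{d-3}(\Delta[Z])=0 .
\end{equation}

\emph{Claim: $\tH_{d-2}(\Delta[P\cup Z])\ne0$.} Write $\partial\omega_C=z+z'$, where $z$ consists of the ridges that meet $A$ and $z'$ of those that do not. By \eqref{eq:front}, a ridge in $z$ is disjoint from $C$ and forms a face with a vertex of $C$. Hence its vertices in $T$ lie in $P$, and its other vertices lie in $Z$. So $z$ is a chain of $\Delta[P\cup Z]$. The cycle $\partial z=\partial z'$ involves no vertex of $A$, so it lies in $\Delta[Z]$. By \eqref{eq:Z}, $\partial z=\partial\beta$ for some $(d-2)$-chain $\beta$ of $\Delta[Z]$. Thus $z+\beta$ is a cycle of $\Delta[P\cup Z]$.

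Suppose that $z+\beta=\partial\eta$ for a chain $\eta$ of $\Delta[P\cup Z]$. Then $\partial(\omega_C+\eta)=z'+\beta$ involves no vertex of $A$. Fix adjacent vertices $a\in P$ and $c\in C$. Two facets sharing a ridge that contains $a$ have the same coefficient in $\omega_C+\eta$. Since $\lk a$ is a pseudomanifold, all facets containing $a$ have the same coefficient. A facet containing $\{a,c\}$ occurs in $\omega_C$ and not in $\eta$, so its coefficient is $1$. A facet containing $\{a,y\}$ does not occur in $\omega_C$, by \eqref{eq:comp}, and does not occur in $\eta$, because $y\notin P\cup Z$. So its coefficient is $0$. This contradiction proves the claim.

By the claim, there is a set $M\subseteq P\cup Z$ such that $\Delta[M]$ is $(d-1)$-minimal. We have $u\notin M$, because $M\subseteq N[T]$. If $M\subseteq N(y)$, then $\Delta[M]$ would be a proper induced subcomplex of the $(d-2)$-pseudomanifold $L$ with $\tH_{d-2}\ne0$, which is impossible. So there is a vertex $x\in M\setminus N(y)$. Since $P\subseteq N(y)$, we have $x\in Z$. In particular $x\ne y$, and so $x\in O$.

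By Lemma~\ref{lem:min} applied to $\Delta[M]$, we have $|N[x]\cap M|\ge1+2(d-2)=D$. Since $N[x]$ meets only one class, $P$ has at least $q_C-1$ vertices outside $N[x]$. Therefore $|P\cup Z|\ge D+q_C-1$.
\end{proof}

Write $\lambda_L$ and $\varphi_L$ for $\lambda$ and $\varphi$ computed in the flag normal $(d-2)$-pseudomanifold $L$. Thus $\varphi_L(A)=\lambda_L(A)-(D-2)(|A|-1)$.

\begin{proposition}\label{prop:rec}
$\displaystyle\varphi(T)\ \ge\ \varphi_L(A)+\sum_{C\in\cC}\big(\varphi(C)+s_C\big).$
\end{proposition}

\begin{proof}
An edge that meets $T$ either meets exactly one $C\in\cC$, or lies inside $A$, or joins $A$ to a vertex outside $T$. Hence
\[
e(T)=\sum_{C\in\cC}e(C)+f_1(\Delta[A])+\sum_{x\in N(A)\setminus T}|N(x)\cap A| .
\]
A vertex of $N(T)$ lies in $N(A)\setminus T$ or in $N(C)\setminus N[A]$ for some $C\in\cC$. Hence
\[
|N(T)|\le|N(A)\setminus T|+\sum_{C\in\cC}\big(|N(C)|-|N(C)\cap N[A]|\big).
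\]
By \eqref{eq:comp}, $N(A)\setminus T$ is the disjoint union of $N(A)\cap N(y)$, $\{y\}$ and $O$. The first of these sets is the neighborhood of $A$ in $L$, and $y$ is adjacent to all of $A$. Subtracting the two displays and using \eqref{eq:lambda} in $L$, we get
\[
\lambda(T)\ge\sum_{C\in\cC}\big(\lambda(C)+|N(C)\cap N[A]|\big)+\lambda_L(A)+(|A|-1)+\sum_{x\in O}\big(|N(x)\cap A|-1\big).
\]
By definition, $\lambda(C)+|N(C)\cap N[A]|=\varphi(C)+s_C+D|C|+(q_C-1)$. So Lemma~\ref{lem:tree} gives
\[
\lambda(T)\ge\sum_{C\in\cC}\big(\varphi(C)+s_C\big)+D\,|T\setminus A|+\varphi_L(A)+(D-2)(|A|-1)+2(|A|-1),
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
We use induction on $d$, and for fixed $d$ on $|T|$. If $d=2$, then $D=1$ and $\lambda(T)\ge f_1(\Delta[T])\ge|T|-1$.

Let $d\ge3$. Since $\Delta$ is connected and $N[T]\ne V$, some $y\in N(T)$ has a neighbor $u\notin N[T]$, so we are in the Setting. The set $A$ is connected in $L$, and $u$ is a vertex of $L$ outside $N[A]$. So $\varphi_L(A)\ge0$ by induction on $d$. Each $C\in\cC$ is smaller than $T$ and has $u\notin N[C]$, so $\varphi(C)\ge0$ by induction on $|T|$. Now apply Proposition~\ref{prop:rec} and Lemma~\ref{lem:key}.
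\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $v$ have degree $m$ and put $T=V\setminus N[v]$. By Lemma~\ref{lem:basic}(b), $T$ is connected and $N(T)=N(v)$. So $e(T)=\varphi(T)+m+D(n-m-2)$. Also $f_1(\Delta)=f_1(\lk v)+m+e(T)$. Hence
\[
f_1(\Delta)-Dn=f_1(\lk v)-(D-2)m-2D+\varphi(T).
\]
Since $2d(d-2)-2D=2(d-1)(d-3)$, this says
\begin{equation}\label{eq:link}
\gamma_2(\Delta)=\gamma_2(\lk v)+\varphi\big(V\setminus N[v]\big).
\end{equation}
As $v\notin N[T]$, Theorem~\ref{thm:contr} gives $\gamma_2(\Delta)\ge\gamma_2(\lk v)$. A $1$-pseudomanifold is a cycle and has $\gamma_2=f_1-f_0=0$. So $\gamma_2\ge0$ in all dimensions, by induction. The bound on $g_2$ follows from the identity $g_2=\gamma_2+(d-3)(n-\frac{3d}2)$.

For the other face numbers we use the McMullen--Perles--Walkup reduction, as in \cite[Proposition 3.2]{Nevo09}. The case $j=1$ is done, and it also holds for $d=2$. Let $2\le j\le d-1$. We can write $f_{j-1}(J_{d-1,m})=\alpha m-\beta$, where $\alpha>0$ and $\beta$ do not depend on $m$. By induction on $j$,
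\[
(j+1)f_j(\Delta)=\sum_{v\in V}f_{j-1}(\lk v)\ \ge\ 2\alpha f_1(\Delta)-\beta n\ \ge\ 2\alpha f_1(J_{d,n})-\beta n=(j+1)f_j(J_{d,n}).
\]
The last step holds because every vertex link of $J_{d,n}$ has the form $J_{d-1,m}$. Equality throughout forces $\gamma_2(\Delta)=0$. Conversely, if $\gamma_2(\Delta)=0$, then all vertex links have $\gamma_2=0$, and equality holds throughout by induction.
\end{proof}

\section{The case of equality}\label{sec:eq}

Let $d\ge3$. By Lemma~\ref{lem:basic}(d) applied to links, every vertex of $\Delta$ has at least $D+1$ neighbors. Likewise, the ends of an edge have at least $D-1$ common neighbors, with equality only if the link of the edge is octahedral.

\begin{proposition}\label{prop:edge}
If $\gamma_2(\Delta)=0$ and $\Delta$ is not octahedral, then some edge of $\Delta$ lies in no induced $4$-cycle.
\end{proposition}

\begin{proof}
Call a connected set $T$ \emph{tight} if $\varphi(T)=0$. Call it \emph{two-sided} if there is a connected set $U$, disjoint from $N[T]$, with $N(T)\subseteq N(U)$. All terms on the right side of Proposition~\ref{prop:rec} are nonnegative. So, in the Setting of Section~\ref{sec:flag},
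\begin{equation}\label{eq:tight}
\text{if $T$ is tight, then every $C\in\cC$ is tight and $|N(C)\cap N[A]|=D-1+q_C$.}
\end{equation}

As $\Delta$ is not octahedral, some vertex $v$ has at least two non-neighbors. The set $V\setminus N[v]$ is two-sided, and it is tight by \eqref{eq:link}. So we may choose a smallest tight two-sided set $T$ with $|T|\ge2$. Fix $U$ as in the definition, put $S=N(T)$, and put $I_y=T\setminus N(y)$ for $y\in S$. Each $y\in S$ has a neighbor in $U$, so it can serve as the vertex $y$ of the Setting.

\smallskip
\emph{Step 1. For each $y\in S$, the set $I_y$ is independent. Equivalently, every vertex of $S$ is adjacent to an end of every edge inside $T$.}

Let $K$ be a component of $I_y$. The connected set $U\cup\{y\}$ is disjoint from $N[K]$, and
\[
N(K)\subseteq(S\setminus\{y\})\cup(T\cap N(y))\subseteq N(U\cup\{y\}).
\]
So $K$ is two-sided. Let $T'$ be a minimal tight set with $K\subseteq T'\subseteq T$. If $T'$ met $N(y)$, then \eqref{eq:tight}, applied to $T'$ and $y$, would give a smaller tight set containing $K$. Hence $T'\subseteq I_y$, so $T'=K$ and $K$ is tight. By the choice of $T$, we have $|K|=1$.

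\smallskip
\emph{Step 2. We have $|S|\ge D+1$, and $S\not\subseteq N[x]$ for every $x\in S\cup T$.}

By Lemma~\ref{lem:basic}(c), $|S|\ge D+1$ and $\tH_{d-2}(\Delta[S])\ne0$. Suppose that $S\subseteq N[x]$. If $x\in S$, then $\Delta[S]$ is a cone. If $x\in T$, then $\Delta[S]$ is a proper induced subcomplex of $\lk x$, because $x$ has a neighbor in $T$. In both cases $\tH_{d-2}(\Delta[S])=0$, a contradiction.

\smallskip
Call $y\in S$ \emph{mixed} if $I_y\ne\emptyset$ and $T\cap N(y)$ contains an edge.

\smallskip
\emph{Step 3. Let $y$ be mixed, let $t\in I_y$ and let $x\in S\setminus N[y]$. Then $x$ is mixed and adjacent to $t$, and $N(t)\setminus N[x]$ consists of a single vertex, which lies in $I_x$.}

Apply the Setting with a component $A$ of $T\cap N(y)$ that contains an edge. By Step 1, $S\subseteq N(A)$. So $x\in O$, and $N(C)\subseteq S\cup A\subseteq N[A]$ for each $C\in\cC$. Then \eqref{eq:tight} gives $|N(C)|=D-1+q_C$. If $C$ contained an edge, Step 1 would give $S\subseteq N(C)$, and so $|N(C)|\ge|S|+q_C\ge D+1+q_C$. Hence every $C\in\cC$ is a single vertex. In particular $\{t\}\in\cC$. Writing $q=q_{\{t\}}$, we have $|N(t)|=D-1+q$, and so $q\ge2$.

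If $x$ were not adjacent to $t$, then by Step 1 it would be adjacent to all neighbors of $t$ in $A$, giving $q=1$. So $x$ is adjacent to $t$. Then $|N(t)\cap N[x]|\ge D$, and so $|N(t)\setminus N[x]|\le q-1$. On the other hand, $N[x]$ meets only one class, so $N(t)\setminus N[x]$ contains at least $q-1$ vertices of $A$. Therefore $N(t)\setminus N[x]$ is contained in $A$, and hence in the independent set $I_x$. It is also connected, by Lemma~\ref{lem:basic}(b) applied in $\lk t$. So it is a single vertex. Finally, $t$ has at least two neighbors in $A$, so one of them is adjacent to $x$. Thus $T\cap N(x)$ contains an edge, and $x$ is mixed.

\smallskip
\emph{Step 4. The proposition holds if there is a mixed vertex $y$.}

Choose $t\in I_y$ and, using Step 2, choose $x\in S\setminus N[y]$. By Step 3, $x$ is mixed and adjacent to $t$, and $N(t)\setminus N[x]=\{t'\}$ with $t'\in I_x$. Apply Step 3 again with $(x,t',y)$ in place of $(y,t,x)$. We find that $y$ is adjacent to $t'$ and that $N(t')\setminus N[y]$ is a single vertex, which must be $t$.

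In $\lk t$, the only non-neighbor of $x$ is $t'$. By Lemma~\ref{lem:basic}(b), $t'$ is adjacent to every neighbor of $x$ in $\lk t$. So $N(t)\setminus N[t']=\{x\}$. In the same way, $N(t')\setminus N[t]=\{y\}$. Since $x$ and $y$ are not adjacent, the edge $tt'$ lies in no induced $4$-cycle.

\smallskip
\emph{Step 5. The proposition holds if there is no mixed vertex.}

By Step 2, some $I_y$ is nonempty. Whenever $I_y\ne\emptyset$, both $I_y$ and $T\cap N(y)$ are independent. So $T$ induces a connected bipartite graph, with sides $T_1$ and $T_2$, say, and $T\cap N(y)\in\{T,T_1,T_2\}$ for every $y\in S$. By Step 2, both $T_1$ and $T_2$ occur. Let $ab$ be an edge inside $T$, and let $r\ge D-1$ be the number of common neighbors of $a$ and $b$. These neighbors lie in $S$ and are adjacent to all of $T$. By \eqref{eq:lambda},
\[
D(|T|-1)=\lambda(T)\ge(|T|-1)+r(|T|-1)+(|T_1|-1)+(|T_2|-1).
\]
Hence $T=\{a,b\}$ and $r=D-1$. So $\lk ab$ is octahedral and has $2(d-2)(d-3)$ edges.

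Let $\mu$ be the number of edges between $N(a)\setminus N[b]$ and $N(b)\setminus N[a]$. This is the number of induced $4$-cycles containing $ab$. We show that $\mu=0$ by counting the edges of $\Delta$ in three groups.

First, by inclusion--exclusion,
\[
f_1(\Delta[S])=f_1(\lk a)+f_1(\lk b)-2(D-1)-2(d-2)(d-3)+\mu .
\]
Both links have $\gamma_2\ge0$, and $|N(a)|+|N(b)|=|S|+D+1$. Therefore
\begin{align*}
f_1(\Delta[S])&\ge(D-2)(|S|+D+1)-4(d-1)(d-3)-2(D-1)-2(d-2)(d-3)+\mu\\
&=(D-2)|S|-2(d-1)(d-3)+\mu .
\end{align*}
Second, $e(T)=|S|+D$, because $T$ is tight. Third, let $R=V\setminus N[T]$. By Theorem~\ref{thm:contr} and Lemma~\ref{lem:basic}(c), every component $W$ of $R$ satisfies $e(W)\ge D|W|+|N(W)|-D\ge D|W|$. The component containing $U$ has $N(W)=S$. So $e(R)\ge D|R|+|S|-D$.

Adding the three counts gives
\[
f_1(\Delta)\ge D(|V|-2)-2(d-1)(d-3)+\mu=D|V|-2d(d-2)+\mu .
\]
Thus $\mu\le\gamma_2(\Delta)=0$.
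\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Delta/ab$ be the complex obtained by identifying the ends of an edge $ab$. It has one vertex and $1+f_0(\lk ab)$ edges fewer than $\Delta$. So
\begin{equation}\label{eq:contract}
\gamma_2(\Delta)=\gamma_2(\Delta/ab)+\big(f_0(\lk ab)-(2d-4)\big).
\end{equation}
The octahedral sphere has $\gamma_2=0$, so this proves the ``if'' direction, as noted in \cite{LN}.

For the converse we use two known facts.
\begin{itemize}
\item If an edge $ab$ of a closed PL manifold satisfies $\lk ab=\lk a\cap\lk b$, then contracting it gives a PL homeomorphic complex \cite[Theorem 1.4]{Nevo07}. Every edge of a flag complex satisfies this condition.
\item If an edge of a flag complex lies in no induced $4$-cycle, then contracting it gives a flag complex \cite[proof of Corollary 6.2]{LN}.
\end{itemize}
Suppose that $\gamma_2(\Delta)=0$. We use induction on $d$, and for fixed $d$ on the number of vertices. By Theorem~\ref{thm:A}, all vertex links have $\gamma_2=0$. So they are PL spheres: they are cycles if $d=3$, and we use induction if $d>3$. Hence $\Delta$ is a connected closed PL manifold.

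If $\Delta$ is octahedral, we are done. Otherwise let $ab$ be an edge given by Proposition~\ref{prop:edge}. Then $\Delta/ab$ is flag and PL homeomorphic to $\Delta$, so it is a flag normal $(d-1)$-pseudomanifold. Both summands on the right of \eqref{eq:contract} are nonnegative, so both vanish. Thus $\lk ab$ is octahedral, and by induction $\Delta/ab$ has a sequence of the required kind. In particular $\Delta/ab$, and hence $\Delta$, is a PL sphere.
\end{proof}

\section{Rigidity and the proof of Theorem~\ref{thm:C}}\label{sec:rig}

\subsection{Closed graphs}

Let $G$ be a graph on a vertex set $V$, and let $\Cliq(G)$ be its clique complex. For $k\ge1$, let $r_k(G)$ be the rank of the rigidity matrix of $G$ at a generic map $V\to\R^k$. This is the rank function of the generic $k$-dimensional rigidity matroid. For $k\le0$ put $r_k=0$. The \emph{$k$-closure} $\cl_k(G)$ is the graph on $V$ whose edges are the pairs $xy$ with $r_k(G+xy)=r_k(G)$. We call $G$ \emph{$k$-closed} if $\cl_k(G)=G$, and \emph{$k$-rigid} if $\cl_k(G)$ is complete. For $k\ge1$ the latter is the usual generic rigidity in $\R^k$.

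The graph $\cl_k(G)$ is $k$-closed, and induced subgraphs of $k$-closed graphs are $k$-closed. For $k\le0$, the $k$-closed graphs are the complete graphs. We use three standard results, valid for $k\ge1$.
\begin{enumerate}
\item[(R1)] A $k$-rigid graph with $n\ge k+1$ vertices has at least $kn-\binom{k+1}2$ edges.
\item[(R2)] \emph{Coning} \cite{Wh83}. The cone $v*H$ over a graph $H$ satisfies $r_k(v*H)=r_{k-1}(H)+|V(H)|$. Hence $\cl_k(v*H)=v*\cl_{k-1}(H)$.
\item[(R3)] \emph{Vertex splitting} \cite{Wh90}. If the ends of an edge $uy$ of $G$ have at least $k-1$ common neighbors and the contracted graph $G/uy$ is $k$-rigid, then $G$ is $k$-rigid.
\end{enumerate}
By (R2), the neighbors of a vertex in a $k$-closed graph induce a $(k-1)$-closed graph. This is also true, trivially, for $k\le0$. Iterating, we obtain:
\begin{enumerate}
\item[(R4)] If $K$ is a clique of a $k$-closed graph $G$, then the link of $K$ in $\Cliq(G)$ is the clique complex of a $(k-|K|)$-closed graph.
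\end{enumerate}

\subsection{A homological lemma}

The next lemma is a variant of a spectral sequence argument of Kalai and Meshulam \cite{KM}.

\begin{lemma}\label{lem:KM}
Let $X\subseteq Y$ be complexes with the same vertex set, and let $d\ge1$. Suppose that for every face $K\in Y$, including $K=\emptyset$, and every $0\le a\le d-1$,
\[
\tH_{a-1}(X[K])\ne0\quad\Longrightarrow\quad\tH_{d-a-1}(\lk_YK)=0 .
\]
Then $\tH_{d-1}(X)$ is spanned by the images of the groups $\tH_{d-1}(X[Q])$ with $Q\in Y$.
\end{lemma}

\begin{proof}
Let $\cE$ be the vector space with a basis of symbols $(\sigma;K_0,\dots,K_p)$, where $p\ge0$, the $K_0\subsetneq\dots\subsetneq K_p$ are faces of $Y$, and $\sigma\in X[K_0]$. Both $\sigma$ and $K_0$ may be empty. Give this symbol degree $|\sigma|-1+p$. Define its boundary as the sum of all symbols obtained by deleting one vertex of $\sigma$ or, if $p\ge1$, one of the $K_j$. Over $\F_2$ this makes $\cE$ a chain complex.

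Consider the chain map $\cE\to\widetilde C(X)$ that sends $(\sigma;K_0)$ to $\sigma$ and kills the symbols with $p\ge1$. Filter both sides by $|\sigma|$. In the associated graded complex of $\cE$, the summand of a fixed $\sigma$ is a shift of the unaugmented chain complex of the order complex of $\{K\in Y:K\supseteq\sigma\}$, and our map is its augmentation. This poset has least element $\sigma$, so its order complex is a cone. Hence $\cE\to\widetilde C(X)$ induces an isomorphism on homology.

The symbols in which $K_0$ is a facet of $Y$ span a subcomplex $\cE_0=\bigoplus_Q\widetilde C(X[Q])$, where $Q$ runs over the facets of $Y$. It suffices to show that $H_{d-1}(\cE/\cE_0)=0$. The boundary map never decreases $K_0$, so we may filter $\cE/\cE_0$ by $|K_0|$. The associated graded complex has one summand for each non-facet $K=K_0$. Up to a shift by one, this summand is the tensor product of $\widetilde C(X[K])$ with the augmented chain complex of the barycentric subdivision of $\lk_YK$. Its homology in degree $d-1$ is therefore
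\[
\bigoplus_{a=0}^d\tH_{a-1}(X[K])\otimes\tH_{d-a-1}(\lk_YK).
\]
The terms with $a\le d-1$ vanish by hypothesis. The term with $a=d$ vanishes because $\lk_YK\ne\{\emptyset\}$.
\end{proof}

\subsection{A vanishing theorem}

Note that $k_2(d)=\lceil3d/2\rceil-2$. The use of edge contraction and vertex splitting in the next proof goes back to Fogelsanger \cite{Fogelsanger} and Whiteley \cite{Wh90}.

\begin{theorem}\label{thm:vanish}
If $d\ge1$, $k\le k_2(d)$ and $G$ is a $k$-closed graph, then $\tH_{d-1}(\Cliq(G))=0$.
\end{theorem}

\begin{proof}
If $k\le0$, then $G$ is complete and the claim is clear. This covers $d=1$. Let $d\ge2$ and $k\ge1$. We use induction on $d$, and for fixed $d$ on the number of vertices. Since $k_2(d)-\lceil3a/2\rceil\le k_2(d-a)$, the induction on $d$ gives the following.
\begin{enumerate}
\item[$(*)$] If $1\le a\le d-1$ and $H$ is $(k-m)$-closed with $m\ge\lceil3a/2\rceil$, then $\tH_{d-a-1}(\Cliq(H))=0$.
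\end{enumerate}

Suppose that $X=\Cliq(G)$ has $\tH_{d-1}(X)\ne0$. By the induction on the number of vertices, $X$ is $d$-minimal. Fix a vertex $u$. By Lemma~\ref{lem:min}, $\tH_{d-2}(\lk u)\ne0$. By (R4) and induction on $d$, this forces $k-1>k_2(d-1)$. So $d$ is odd, $d\ge3$, and $k=k_2(d)=(3d-3)/2$.

Choose a $(d-1)$-minimal induced subcomplex of $\lk u$ and a vertex $y$ in it. By Lemma~\ref{lem:min}, $u$ and $y$ have at least $2d-4$ common neighbors, and $2d-4\ge k-1$ because $d\ge3$. We will show that $G/uy$ is $k$-rigid. Then $G$ is $k$-rigid by (R3). Being $k$-closed, $G$ is then complete, which contradicts $\tH_{d-1}(X)\ne0$.

\smallskip
\emph{Step 1. The graph $G-u-y$ is $(k-1)$-rigid.}

Let $H=\cl_{k-1}(G-u-y)$, and let $Y$ be the join of $\Cliq(H)$ with the full simplex on $\{u,y\}$. Then $X\subseteq Y$. We check the hypothesis of Lemma~\ref{lem:KM}. Let $K\in Y$ and $0\le a\le d-1$, with $\tH_{a-1}(X[K])\ne0$.

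If $K$ misses $u$ or $y$, then $\lk_YK$ is a cone. Otherwise $a\ge1$. We have $|K|\ge2a$ by Lemma~\ref{lem:size}, and $|K|\ge3$ because $X[\{u,y\}]$ is acyclic. Hence
\[
m:=|K|-1\ge\max(2a-1,\,2)\ge\lceil3a/2\rceil .
\]
Now $\lk_YK$ is the link of $K\setminus\{u,y\}$ in $\Cliq(H)$. By (R4), it is the clique complex of a $(k-m)$-closed graph. So $\tH_{d-a-1}(\lk_YK)=0$ by $(*)$.

By Lemma~\ref{lem:KM}, $\tH_{d-1}(X[Q])\ne0$ for some $Q\in Y$. Since $X$ is $d$-minimal, $Q$ is the whole vertex set. So $H$ is complete.

\smallskip
\emph{Step 2. Let $w$ be the contracted vertex of $G'=G/uy$. Then $w$ is adjacent in $\cl_k(G')$ to every other vertex.}

Put $X'=\Cliq(G')$ and $Y'=\Cliq(\cl_k(G'))$. We check the hypothesis of Lemma~\ref{lem:KM} for $X'\subseteq Y'$. Let $K\in Y'$ and $0\le a\le d-1$, with $\tH_{a-1}(X'[K])\ne0$. If $a=0$, then $K=\emptyset$, and $\tH_{d-1}(Y')=0$ because $\cl_k(G')$ is $k$-closed and has fewer vertices than $G$. If $a\ge1$, then $|K|\ge2a\ge\lceil3a/2\rceil$, and we use (R4) and $(*)$. So $\tH_{d-1}(X')$ is spanned by the images of the groups $\tH_{d-1}(X'[Q])$ with $Q\in Y'$.

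Suppose that a vertex $t\ne w$ is not adjacent to $w$ in $\cl_k(G')$. Then every $Q\in Y'$ misses $w$ or $t$. If $Q$ misses $w$, then $X'[Q]=X[Q]$ is a proper induced subcomplex of $X$, so $\tH_{d-1}(X'[Q])=0$. Hence all of $\tH_{d-1}(X')$ comes from $X'-t$, and the map $\tH_{d-1}(X')\to H_{d-1}(X',X'-t)$ is zero.

The contraction defines a simplicial map of pairs $(X,X-t)\to(X',X'-t)$. Since $t$ is adjacent to neither $u$ nor $y$, the complexes $X$ and $X'$ have the same faces containing $t$. So this map induces an isomorphism $H_{d-1}(X,X-t)\to H_{d-1}(X',X'-t)$. By naturality, $\tH_{d-1}(X)\to H_{d-1}(X,X-t)$ is zero. This contradicts Lemma~\ref{lem:min} and proves Step 2.

\smallskip
By Step 2, $\cl_k(G')$ contains the cone $w*(G-u-y)$ as a spanning subgraph. This cone is $k$-rigid by Step 1 and (R2). So $\cl_k(G')$ is complete, and $G/uy$ is $k$-rigid, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

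\emph{Rigidity.} Let $G$ be the graph of $\Delta$ and put $Y=\Cliq(\cl_k(G))$, so that $\Delta\subseteq Y$. Let $K\in Y$ and $0\le a\le d-1$, with $\tH_{a-1}(\Delta[K])\ne0$, and put $b=d-a\ge1$. The missing faces of $\Delta[K]$ are missing faces of $\Delta$, so Lemma~\ref{lem:size} gives $|K|\ge a+\lceil a/i\rceil$. Hence
\[
k-|K|\ \le\ b-1+\Big\lceil\frac{d-2}i\Big\rceil-\Big\lceil\frac ai\Big\rceil\ \le\ b-1+\Big\lceil\frac{b-2}i\Big\rceil\ \le\ k_2(b).
\]
The last step uses $i\ge2$; for $b=1$ both of its sides are $0$. By (R4) and Theorem~\ref{thm:vanish}, $\tH_{b-1}(\lk_YK)=0$. So Lemma~\ref{lem:KM} applies, and $\tH_{d-1}(\Delta[Q])\ne0$ for some $Q\in Y$. Since $\Delta$ is $d$-minimal, $Q$ is the whole vertex set. Thus $\cl_k(G)$ is complete, that is, $G$ is $k$-rigid.

\smallskip
\emph{The edge bound.} By Lemma~\ref{lem:size}, $n\ge d+\lceil d/i\rceil\ge k+1$. So (R1) gives $f_1(\Delta)\ge kn-\binom{k+1}2$.

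Now suppose that $i$ divides $d-2$. Then $k_i(d+1)=k+2$. The suspension of $\Delta$ is a $d$-pseudomanifold with no missing faces of dimension greater than $i$. It has $n+2$ vertices and $f_1(\Delta)+2n$ edges. Applying the bound just proved to the suspension gives
\[
f_1(\Delta)\ \ge\ (k+2)(n+2)-\binom{k+3}2-2n=kn-\binom{k+1}2+1 .
\]

\smallskip
\emph{Sharpness.} The examples are Nevo's \cite{Nevo09}. Let $n\ge d+\lceil d/i\rceil$, and write $d=pi+r$ with $p\ge0$ and $2\le r\le i+1$. Let $\Gamma$ be the boundary complex of a stacked $r$-polytope with $m=n-p(i+1)$ vertices. Here $m\ge r+1$, and $m\ge r+2$ if $r=i+1$. So $\Gamma$ has no missing faces of dimension greater than $i$. The same then holds for the $(d-1)$-sphere obtained by joining $\Gamma$ with $p$ copies of the boundary of an $i$-simplex. This sphere has $n$ vertices, and its graph is the $p(i+1)$-fold cone over the graph of $\Gamma$.

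If $r\ge3$, put $\ell=r$; in this case $\varepsilon=0$. If $r=2$, put $\ell=1$; in this case $\varepsilon=1$. In both cases $k=\ell+p(i+1)$ and $f_1(\Gamma)=\ell m-\binom{\ell+1}2+\varepsilon$. Taking a cone preserves this formula, with $(\ell,m)$ replaced by $(\ell+1,m+1)$. So the sphere has exactly $kn-\binom{k+1}2+\varepsilon$ edges. \qed

\end{document}
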